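\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{dfn*}{Definition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\ip}[1]{\langle#1\rangle}
\newcommand{\Real}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathcal{E}}
\newcommand{\PP}{\mathbf{P}}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}

\begin{document}

\title{A structure theorem for collapsing Ricci flows under scalar curvature upper bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider the final time slices of closed $n$-dimensional Ricci flows of definite duration, with scalar curvature bounded from above. The known structure theory for their limits requires a non-collapsing assumption. We treat the collapsed case, and obtain analogues of the theorems of Cheeger and Colding. Every measured Gromov--Hausdorff limit is rectifiable and infinitesimally Hilbertian, all of its tangent cones are $RCD(0,n)$ spaces, and the eigenvalues of the Laplacian converge when the diameters are bounded. If the curvature bound tends to zero and the duration to infinity, the limit itself is $RCD(0,n)$. The proof follows the semi-group method by which Bakry--Ledoux and E.~Milman reversed the inequalities of Cheeger and Maz'ya. The semi-group is replaced by an operator which diffuses backward and then forward along the flow.
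\end{abstract}

\section{Introduction}

Limits of manifolds with Ricci curvature bounded from below have been a central subject in Riemannian Geometry since the work of Gromov and Fukaya \cite{Fukaya}. Cheeger and Colding \cite{CC} showed that such a limit is rectifiable, that lines in its tangent cones split off, and that the spectrum of the Laplacian passes to the limit. These results allow the manifolds to \emph{collapse}, meaning that the volume of unit balls tends to zero. This work concerns the same questions for the Ricci flow, when only the scalar curvature is controlled. We begin by fixing the setting.

Throughout, $M$ is a closed connected manifold of dimension $n\geq 2$, a Ricci flow is a smooth solution of $\partial_t g_t=-2Ric_{g_t}$ on $M$, and $R$ is the scalar curvature. A pointed Riemannian manifold $(M,g,x)$ is regarded as a measure-metric space, with the geodesic distance and with the volume measure normalized so that $B(x,1)$ has mass $1$.

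\begin{dfn*}
Let $\kappa>0$ and $0<r\leq\infty$. We say that $(M,g,x)$ satisfies the \emph{$(\kappa,r)$-flow assumptions} if:
\begin{itemize}
\item $g=g_0$ for some Ricci flow $(g_t)_{t\in[-1/\kappa,0]}$ on $M$.
\item $R_g\leq\kappa$ on the ball $B(x,r)$.
\end{itemize}
\end{dfn*}

The curvature bound is imposed at the final time only, and nothing is assumed about volume, entropy or Ricci curvature.

Flows with bounded scalar curvature have been studied by Bamler--Zhang \cite{BZ}, Chen--Wang \cite{CW} and Bamler \cite{BamlerScalar}, and Bamler \cite{BamlerStructure} later treated general flows. Their results rest on a lower bound for Perelman's entropy \cite{Perelman}, which excludes collapse. Much less is known without it. Huang \cite{Huang} estimated the distortion of distances for certain collapsing initial data. Bamler's volume and heat kernel bounds \cite{BamlerEntropy} and his compactness theorem \cite{BamlerCompact} apply to collapsed flows, and so does the local Sobolev inequality of Chan--Ma--Zhang \cite{CMZ}. These results show that collapsed limits exist, but to our knowledge the problem of describing their structure has remained open. Two examples are worth keeping in mind:
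\begin{itemize}
\item The normalized K\"ahler--Ricci flow on a manifold with semi-ample canonical bundle has bounded scalar curvature \cite{SongTian} and bounded diameter \cite{JianSong}. It collapses unless the manifold is of general type.
\item According to the recent preprint \cite{OpenAI}, in high dimension a closed flow with bounded scalar curvature may become singular. By \cite{Sesum}, its Ricci curvature is then unbounded from below. Products of its time slices with short circles collapse, and no lower Ricci bound is available for them.
\end{itemize}

Our approach comes from E.~Milman's converse to Maz'ya's inequality for capacities \cite{Milman}, which builds on work of Buser \cite{Buser}, Bakry--Ledoux \cite{BakryLedoux} and Ledoux \cite{Ledoux}. The lower curvature bound enters that argument only through a gradient estimate for the heat semi-group. Duality then shows that the semi-group moves a set by an amount controlled by its perimeter.

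Along a Ricci flow, the gradient estimate holds with no curvature assumption. It has led to Poincar\'e and isoperimetric inequalities for conjugate heat kernel measures \cite{HeinNaber,BamlerEntropy,Koirala}. However, the heat operator $P$ of the flow maps functions on one time slice to functions on another, and its adjoint $P^*$ does not obey the same estimate. To study a single slice we will use $Q=PP^*$. The main observation is that the failure of $P^*$ to commute with the gradient is controlled by the scalar curvature of the final slice alone. Consequently, $Q$ can play the role of a heat semi-group with non-negative curvature.

Our main result, Theorem \ref{thm:main}, states that every limit of manifolds satisfying the $(\kappa_i,r_i)$-flow assumptions, with $\kappa_i\leq1$ and $r_i\to\infty$, is rectifiable and has $RCD(0,n)$ tangent cones. The limit is itself $RCD(0,n)$ if $\kappa_i\to0$, and the spectra converge if the diameters are bounded. One step of the proof is Buser's inequality on balls, with a constant depending only on $n$. For the Fano K\"ahler--Ricci flow, which is non-collapsed, uniform Poincar\'e and isoperimetric inequalities were obtained by Tian--Zhang \cite{TianZhang} using the Ricci potential.

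Section \ref{sec:defs} contains the definitions and the results we quote. The operator $Q$ is studied in Section \ref{sec:Q}, and the structure theorem is stated and proved in Section \ref{sec:main}.

\section{Definitions and Preliminaries}\label{sec:defs}

The letters $C,c$ denote positive constants which depend only on $n$ and may change from line to line. We write $\norm{\cdot}$ and $\ip{\cdot,\cdot}$ for the norm and scalar product of $L_2$, and a dot for pointwise scalar products.

\subsection{Measure-Metric Spaces}

By a \emph{space} we mean a proper geodesic metric space $(X,d)$ with a Radon measure $\mu$ of full support. For a locally Lipschitz function $f$, set:
\[
\lip f(x):=\limsup_{y\to x}\frac{|f(y)-f(x)|}{d(x,y)}~,\qquad \lip_a f(x):=\lim_{s\to0}\Lip(f|_{B(x,s)})~.
\]
The second function is upper semi-continuous. We denote by $W^{1,2}(X)$ the Sobolev space, by $|Df|$ the minimal weak upper gradient, and by $\E(f):=\int|Df|^2d\mu$ the energy (see \cite{AGS,GP}). The energy is lower semi-continuous on $L_2(\mu)$, we have $|Df|\leq\lip f$, and the chain and Leibniz rules hold. The space is \emph{infinitesimally Hilbertian} if $\E$ is a quadratic form. In that case $|Df|^2$ polarizes almost everywhere to a bilinear expression $Df\cdot Dh$, and $\E$ defines a Laplacian $\Delta$ and a heat semi-group $H_t=e^{t\Delta}$.

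Suppose that $X$ is isometrically embedded in a proper metric space $Z$, and let $\Lip_c(Z)$ denote the compactly supported Lipschitz functions. By \cite{AGS,DGP}, for every $f\in W^{1,2}(X)$ there are $h_l\in\Lip_c(Z)$ so that:
\begin{equation}\label{eq:density}
h_l\to f\quad\text{and}\quad \lip_a h_l\to|Df|\qquad\text{in }L_2(\mu)~,
\end{equation}
where $\lip_a$ is computed in $Z$.

We write $(X_i,\mu_i,x_i)\to(X,\mu,x)$ for pointed measured Gromov--Hausdorff convergence. We always realize it inside a common proper space $Z$. Thus $X_i\to X$ locally in the Hausdorff sense, $x_i\to x$, and $\mu_i\to\mu$ against $C_c(Z)$. A \emph{tangent cone} of $X$ at $z$ is a limit of $(X,d/s_j,\mu/\mu(B(z,s_j)),z)$ with $s_j\to0$. A \emph{blow-up} of a Lipschitz function $f$ is a corresponding locally uniform limit of $(f-f(z))/s_j$.

\begin{dfn*}
For functions $f_i$ on $X_i$ and $f$ on $X$, we write $f_i\to f$ if for every ball $B\subset Z$ and $\eps>0$ there is $h\in C(Z)$ with $\norm{f-h}_{L_2(B,\mu)}\leq\eps$ and $\limsup_i\norm{f_i-h}_{L_2(B,\mu_i)}\leq\eps$.
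\end{dfn*}

This is the usual strong local $L_2$ convergence. It follows from locally uniform convergence, and implies $\norm{f}\leq\liminf\norm{f_i}$. It is preserved by sums, by multiplication by continuous functions, and by composition with Lipschitz functions.

\begin{lem}\label{lem:recovery}
Let $X_i\to X$ and $r_i\to\infty$. Every $f\in W^{1,2}(X)$ has a \emph{recovery sequence}: functions $f_i\in\Lip_c(Z)$, supported in $B(x_i,r_i)$ for large $i$, with $f_i\to f$, $\norm{f_i}\to\norm{f}$ and $\limsup\E_i(f_i)\leq\E(f)$.
\end{lem}
\begin{proof}
Take $h_l$ as in (\ref{eq:density}). By upper semi-continuity, $\limsup_i\E_i(h_l)\leq\int(\lip_a h_l)^2d\mu$. The $L_2(\mu_i)$ norms of $h_l$ and $h_l-h_{l'}$ converge to their $L_2(\mu)$ norms. So $f_i=h_{l(i)}$ works if $l(i)\to\infty$ slowly enough.
\end{proof}

\subsection{Heat Operators Along a Ricci Flow}\label{subsec:heat}

Fix a Ricci flow $(g_t)_{t\in[-T,0]}$. Balls, their volumes $V(x,s):=|B(x,s)|$, and perimeters refer to $g_0$. With $\Box:=\partial_t-\Delta$ and $\Box^*:=-\partial_t-\Delta+R$, we have:
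\begin{equation}\label{eq:basic}
\frac{d}{dt}\int uv\,dg_t=\int(v\,\Box u-u\,\Box^*v)\,dg_t~,\qquad \Box R=2|Ric|^2~.
\end{equation}
The maximum principle gives $R\geq-n/(2(t+T))$. Set:
\[
\theta:=n/T~,\qquad\rho:=R+2\theta~.
\]
Then $R\geq-\theta$ and $\rho\geq\max(|R|,\theta)$ on $[-T/2,0]$. From now on:
\[
0<\tau\leq\frac{T}{20n}~,\qquad\beta:=e^{\theta\tau}\leq1.06~,\qquad-\tau\leq\sigma\leq t\leq0~.
\]

Let $P_{\sigma,t}$ be the solution operator of $\Box u=0$ from time $\sigma$ to time $t$. Its adjoint $P^*_{\sigma,t}$ solves $\Box^*v=0$ from time $t$ back to time $\sigma$. Omitting the indices, both operators preserve positivity, and:
\begin{itemize}
\item $P1=1$, and so $\int P^*f\,dg_\sigma=\int f\,dg_t$.
\item $P^*1\leq\beta$, and so $\int Ph\,dg_t\leq\beta\int h\,dg_\sigma$ for $h\geq0$.
\item Consequently, $P$ and $P^*$ have $L_2$ norm at most $\sqrt\beta$.
\end{itemize}

On $1$-forms, let $\PP_{\sigma,t}$ be the solution operator of the Hodge heat equation $\partial_t\omega=\Delta\omega-Ric(\omega)$, where $\Delta$ is the connection Laplacian. Then $dP=\PP d$. The adjoint $\PP^*_{\sigma,t}$ solves $-\partial_t\alpha=\Delta\alpha+Ric(\alpha)-R\alpha$. Since $\partial_tg^{ij}=2R^{ij}$, solutions of these two equations satisfy:
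\begin{equation}\label{eq:Bochner}
\Box|\omega|^2=-2|\nabla\omega|^2~,\qquad\Box^*|\alpha|^2=-2|\nabla\alpha|^2-R|\alpha|^2~.
\end{equation}
The next lemma is the well-known Ricci flow version (see e.g. \cite{HaslhoferNaber}) of the gradient estimates used in \cite{BakryLedoux,Milman}.

\begin{lem}\label{lem:BL}
We have $|\PP\omega|\leq P|\omega|$, $|\PP^*\alpha|\leq P^*|\alpha|$, and:
\[
(Ph)^2+2(t-\sigma)|\nabla Ph|^2\leq P(h^2)~.
\]
In particular, $\PP$ and $\PP^*$ have $L_2$ norm at most $\sqrt\beta$.
\end{lem}
\begin{proof}
By (\ref{eq:Bochner}) and Kato's inequality, $\Box\sqrt{|\omega|^2+\eps}\leq0$. This gives the first bound, and the second is its dual. Finally:
\[
P(h^2)-(Ph)^2=2\int_\sigma^tP_{t',t}|\nabla P_{\sigma,t'}h|^2\,dt'\geq2(t-\sigma)|\nabla Ph|^2~.\qedhere
\]
\end{proof}

\subsection{Known Results}

The following is \cite[Theorems 6.1, 7.1 and 8.1]{BamlerEntropy}. Here $\mathcal N_{x,0}$ is the pointed Nash entropy, whose definition we will not need.

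\begin{thm}[Bamler]
Let $s^2\leq T/2$, and set $W:=s^n\exp(\mathcal N_{x,0}(s^2))$. The kernel of $P_{-s^2,0}$ at $x$ is at most $C/W$, and $V(x,As)\leq Ce^{CA^2}W$ for all $A\geq1$. If $R(\cdot,0)\leq s^{-2}$ on $B(x,s)$, then $V(x,s)\geq cW$.
\end{thm}

Eliminating the entropy, we obtain for $h\geq0$, $s^2\leq T/2$ and $A\geq1$:
\begin{gather}
P_{-\tau,0}h(x)\leq\frac{C}{V(x,\sqrt\tau)}\int h\,dg_{-\tau}~,\label{eq:kernel}\\
R(\cdot,0)\leq s^{-2}\text{ on }B(x,s)\quad\Rightarrow\quad V(x,As)\leq Ce^{CA^2}V(x,s)~.\label{eq:doubling}
\end{gather}
These estimates, and all those derived from them below, are unchanged when the measures $dg_t$ are multiplied by a common constant.

The $RCD(0,n)$ spaces are the infinitesimally Hilbertian spaces which satisfy the Lott--Sturm--Villani condition $CD(0,n)$. We will recognize them by the following criterion from \cite{EKS} (see also \cite{AGS2,AMS}).

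\begin{thm}[Erbar--Kuwada--Sturm]\label{thm:EKS}
Let $X$ be infinitesimally Hilbertian, with $\mu(B(x,r))\leq Ce^{Cr^2}$ for some $x$ and all $r$. Assume that every $f\in W^{1,2}(X)$ with $|Df|\leq1$ has a $1$-Lipschitz representative, and that for all $f\in W^{1,2}(X)$ and $t>0$:
\begin{equation}\label{eq:BLn}
|DH_tf|^2+\frac{2t}{n}(\Delta H_tf)^2\leq H_t(|Df|^2)\qquad\mu\text{-a.e.}
\end{equation}
Then $X$ is $RCD(0,n)$.
\end{thm}

Repeated use of the splitting theorem \cite{Gigli} gives:

\begin{thm}[Gigli]\label{thm:split}
Every $RCD(0,n)$ space is isometric to a product $\Real^q\times Y'$, where $0\leq q\leq n$ and $Y'$ is a geodesic space containing no line.
\end{thm}

We call $X$ a \emph{PI space} if for all balls $B=B(z,s)$ with $s\leq1/2$ and all $f\in W^{1,2}(X)$:
\begin{equation}\label{eq:PI}
\mu(B(z,2s))\leq C\mu(B)~,\qquad\inf_{a\in\Real}\int_B|f-a|\,d\mu\leq Cs\int_B|Df|\,d\mu~.
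\end{equation}
Since $X$ is geodesic, these inequalities extend by chaining to any bounded range of radii, with larger constants. In the next theorem, (a) and (b) are from \cite[Sections 4 and 6]{Cheeger}, (c) is from \cite[Sections 8 and 10]{Cheeger} (see also \cite{CKS}), and (d) is from \cite{DMR}.

\begin{thm}[Cheeger, De Philippis--Marchese--Rindler]\label{thm:Cheeger}
Let $X$ be a PI space which is not a point. Up to a null set, $X$ is covered by countably many Borel sets $U$, each with a Lipschitz map $\varphi:X\to\Real^k$, $k=k(U)$, so that the following holds for every Lipschitz function $f$.
\begin{enumerate}
\item[(a)] For a.e. $z\in U$, $|a|_z:=\lip(a\cdot\varphi)(z)$ is a norm on $\Real^k$, and there is $a\in\Real^k$ with $\lip(f-a\cdot\varphi)(z)=0$.
\item[(b)] $|Df|=\lip f$ almost everywhere.
\item[(c)] For a.e. $z$ with $L:=\lip f(z)>0$, every blow-up $\hat f$ at $z$ is $L$-Lipschitz, and the tangent cone contains a line $\gamma$ through its base point with $\hat f(\gamma(s))=Ls$ for all $s\in\Real$.
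\item[(d)] $\varphi_\#(\mu|_U)$ is absolutely continuous with respect to Lebesgue measure.
\end{enumerate}
\end{thm}

\section{The Smoothing Operator}\label{sec:Q}

We keep the notation of Subsection \ref{subsec:heat}, and abbreviate $P=P_{-\tau,0}$ and $\PP=\PP_{-\tau,0}$. For a Lipschitz function $f$ on $(M,g_0)$, define:
\[
Q_\tau f:=PP^*f~,\qquad e(f):=\Big(\int\rho f^2dg_0\Big)^{1/2}~,\qquad N(f):=\norm{df}+e(f)~.
\]
The operator $Q_\tau$ is self-adjoint with spectrum in $[0,\beta]$. It preserves positivity, and $Q_\tau1\leq\beta$.

\subsection{Commuting with the gradient}

\begin{prop}\label{prop:comm}
For every Lipschitz $f$ and $\sigma\in[-\tau,0]$:
\[
\norm{dP_{\sigma,0}^*f-\PP_{\sigma,0}^*df}\leq\sqrt\beta\,e(f)~.
\]
\end{prop}
\begin{proof}
Let $\omega_\sigma$ be a smooth $1$-form at time $\sigma$, and let $\omega_t=\PP_{\sigma,t}\omega_\sigma$. The divergence commutes with the Hodge Laplacian, and $g^{ij}\partial_t\Gamma_{ij}^k=0$ by the contracted Bianchi identity. Therefore:
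\[
\Box\dv\omega=2\,Ric\cdot\nabla\omega~.
\]
Apply Duhamel's formula to this equation, to (\ref{eq:basic}) and to (\ref{eq:Bochner}). By Cauchy--Schwarz, we obtain pointwise:
\begin{align*}
(\dv\omega_0-P_{\sigma,0}\dv\omega_\sigma)^2
&\leq\int_\sigma^0P_{t,0}(2|Ric|^2)\,dt\;\int_\sigma^0P_{t,0}(2|\nabla\omega|^2)\,dt\\
&=(\rho_0-P_{\sigma,0}\rho_\sigma)\,(P_{\sigma,0}|\omega_\sigma|^2-|\omega_0|^2)\\
&\leq\rho_0\,P_{\sigma,0}|\omega_\sigma|^2~.
\end{align*}
Integrating by parts, we conclude that:
\[
\ip{dP_{\sigma,0}^*f-\PP_{\sigma,0}^*df,\omega_\sigma}=\int f\,(\dv\omega_0-P_{\sigma,0}\dv\omega_\sigma)\,dg_0\leq\sqrt\beta\,e(f)\norm{\omega_\sigma}~.\qedhere
\]
\end{proof}

\subsection{Approximate semi-group estimates}

Part (a) below says that $Q_\tau$ nearly solves the heat equation of the fixed metric $g_0$, at double speed. Part (d) replaces the dual estimate of Ledoux used in \cite{Milman}.

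\begin{prop}\label{prop:Q}
Let $f,\psi$ be Lipschitz, and write $V_\tau=V(\cdot,\sqrt\tau)$.
\begin{enumerate}
\item[(a)] We have $\big|\frac{d}{d\tau}\ip{\psi,Q_\tau f}\big|\leq4N(\psi)N(f)$, and:
\[
\Big|\frac{d}{d\tau}\ip{\psi,Q_\tau f}+2\ip{d\psi,dQ_\tau f}\Big|\leq4\,e(\psi)N(f)~.
\]
\item[(b)] The functions $u=Q_\tau f$ and $G=P|\nabla P^*f|$ satisfy:
\begin{gather*}
\norm{u-f}\leq3\sqrt\tau N(f)~,\qquad|\nabla u|\leq G~,\qquad\norm{G}\leq\beta N(f)~,\\
|u|\leq C\norm{f}V_\tau^{-1/2}~,\qquad G+\sqrt\tau|\nabla G|\leq CN(f)V_\tau^{-1/2}~.
\end{gather*}
\item[(c)] $|\nabla Q_\tau f|\leq Q_\tau|\nabla f|+C\,e(f)V_\tau^{-1/2}$.
\item[(d)] If $0\leq f\leq1$, then $\ip{f,f-Q_\tau f}\leq6\sqrt\tau\int|\nabla f|\,dg_0+4\tau\,e(f)^2$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $v=P^*f$ and $w=P^*\psi$. We have $v^2\leq\beta P^*(f^2)$, $|R|\leq\rho$ and $P\rho_{-\tau}\leq\rho_0$. Together with Proposition \ref{prop:comm}, this gives:
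\begin{equation}\label{eq:v}
\norm{dv}\leq\sqrt\beta N(f)~,\qquad\int|R|v^2dg_{-\tau}\leq\beta\,e(f)^2~,
\end{equation}
and similarly for $w$. Differentiating $\ip{\psi,Q_\tau f}=\int wv\,dg_{-\tau}$, we get:
\begin{equation}\label{eq:derivative}
\frac{d}{d\tau}\ip{\psi,Q_\tau f}=-2\ip{dw,dv}-\int Rwv\,dg_{-\tau}~.
\end{equation}
Moreover $\ip{d\psi,dQ_\tau f}=\ip{\PP^*d\psi,dv}$, so by Proposition \ref{prop:comm}:
\begin{equation}\label{eq:swap}
|\ip{dw,dv}-\ip{d\psi,dQ_\tau f}|\leq\sqrt\beta\,e(\psi)\norm{dv}~.
\end{equation}
These three displays imply (a).

For (b), use the operator inequality $(1-Q_\tau)^2\leq(1-Q_\tau)+(\beta-1)\beta$. Since $\beta-1\leq\beta\theta\tau$ and $\theta\norm{f}^2\leq e(f)^2$, part (a) gives $\norm{u-f}^2\leq(4+\beta^2)\tau N(f)^2$. The next two bounds follow from Lemma \ref{lem:BL} and (\ref{eq:v}). By Lemma \ref{lem:BL} and (\ref{eq:kernel}), every $h$ satisfies:
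\begin{equation}\label{eq:pointwise}
(Ph)^2+2\tau|\nabla Ph|^2\leq C\norm{h}^2/V_\tau~.
\end{equation}
Taking $h=v$ and $h=|\nabla v|$ gives the last two bounds.

For (c), write $G\leq P|\PP^*df|+P|dv-\PP^*df|$. The first term is at most $Q_\tau|\nabla f|$, and the second is estimated by (\ref{eq:pointwise}) and Proposition \ref{prop:comm}.

Finally, if $0\leq f\leq1$ then $0\leq v\leq\beta$, and so $|\nabla Q_\tau f|\leq\beta/\sqrt{2\tau}$ by Lemma \ref{lem:BL}. Using (\ref{eq:swap}) with $\psi=f$ and Young's inequality:
\[
\norm{dv}^2\leq\frac{2\beta}{\sqrt{2\tau}}\int|\nabla f|\,dg_0+\beta\,e(f)^2~.
\]
Insert this into (\ref{eq:derivative}) and integrate in $\tau$ to obtain (d).
\end{proof}

\subsection{Isoperimetric inequalities on balls}

Under a lower Ricci bound, the following theorem is due to Buser \cite{Buser}.

\begin{thm}\label{thm:Buser}
Let $(M,g,x_0)$ satisfy the $(r^{-2},r)$-flow assumptions, and let $B=B(x_0,r)$. Then for every open $\Omega\subset M$ with smooth boundary:
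\[
\min(|B\cap\Omega|,|B\setminus\Omega|)\leq Cr\Per(\Omega;B)~.
\]
Consequently, $\inf_{a\in\Real}\int_B|f-a|\,dg\leq Cr\int_B|\nabla f|\,dg$ for all Lipschitz $f$.
\end{thm}
\begin{proof}
Take $T=r^2$, so that $\rho\leq(2n+1)r^{-2}$ on $B$. We first show that there is $\eps=\eps(n)\in(0,1/30)$ with the following property. If $s\leq\eps r$, $B(z,30s)\subset B$, and $\Omega$ occupies exactly half of $B(z,s)$, then:
\begin{equation}\label{eq:half}
p:=\Per(\Omega;B(z,30s))\geq cV/s~,\qquad\text{where }V:=V(z,s)~.
\end{equation}

We may assume that $p\leq V/s$. By (\ref{eq:doubling}), $V(z,30s)\leq CV$. The co-area formula provides $s'\in(s,2s)$ with $\Per(B(z,s'))\leq CV/s$. The sets $F_1=B(z,s')\cap\Omega$ and $F_2=B(z,s')\setminus\Omega$ then have volume at least $V/2$ and perimeter at most $CV/s$. Let $\tau=\delta^2s^2$, with $\delta^2\leq1/(20n)$. Applying Proposition \ref{prop:Q}(d) to smooth approximations of $\chi_{F_j}$, we get:
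\[
\frac1{|F_j|}\int_{F_j}(1-Q_\tau\chi_{F_j})\,dg\leq C\delta~.
\]
Fix $\delta=\delta(n)$ so that the right hand side is at most $0.1$. There are then points $y_j\in F_j$ with $Q_\tau\chi_{F_j}(y_j)\geq0.9$.

Let $\eta:M\to[0,1]$ be $\frac1{20s}$-Lipschitz, equal to $1$ on $B(z,2s)$ and to $0$ outside $B(z,22s)$. Set $f=\eta\chi_\Omega$. Since $\chi_{F_1}\leq f\leq1-\chi_{F_2}$:
\[
Q_\tau f(y_1)-Q_\tau f(y_2)\geq0.9-(\beta-0.9)\geq0.7~.
\]
On the other hand, $e(f)\leq C\sqrt V/r$, and $V_\tau\geq cV$ on $B(z,2s)$ by (\ref{eq:doubling}). Apply Proposition \ref{prop:Q}(c), again after approximating $\chi_\Omega$. We bound the contribution of $\nabla\eta$ using $Q_\tau1\leq\beta$, and that of $\partial\Omega$ using (\ref{eq:kernel}). This gives:
\[
|\nabla Q_\tau f|\leq\frac{\beta}{20s}+\frac{Cp}{V}+\frac Cr\qquad\text{on }B(z,2s)~.
\]
The points $y_1,y_2$ are joined within $B(z,2s)$ by a path of length at most $4s$. Hence $0.7\leq0.3+Csp/V+C\eps$, which proves (\ref{eq:half}) if $\eps$ is small enough.

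We conclude by a standard covering argument. Replacing $\Omega$ by its exterior if necessary, assume that it occupies at most half of $B(x_0,\eps r)$. Given $y\in B\cap\Omega$, let $\gamma:[0,r]\to B$ follow a minimizing geodesic from $y$ to $x_0$ at unit speed, and then remain at $x_0$. Then $B(\gamma(a),a)\subset B$ for all $a\in(0,r]$. The proportion of $B(\gamma(a),\eps a)$ occupied by $\Omega$ is continuous in $a$, equals $1$ for small $a$, and is at most $1/2$ at $a=r$. So it equals $1/2$ for some $a$, and $y\in B(\gamma(a),2a)$.

By Vitali's lemma, we may select disjoint balls $B(z_j,2a_j)$ of this kind so that the balls $B(z_j,10a_j)$ cover $B\cap\Omega$. By (\ref{eq:doubling}) and (\ref{eq:half}):
\[
|B\cap\Omega|\leq C\sum_jV(z_j,\eps a_j)\leq Cr\sum_j\Per(\Omega;B(z_j,a_j))\leq Cr\Per(\Omega;B)~.
\]
The functional form follows from the co-area formula, taking $a$ to be a median of $f$ on $B$.
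\end{proof}

\subsection{Passing to the limit}

In general, the energy is not lower semi-continuous along a converging sequence of spaces. Under a lower Ricci bound it is, and this can be proved by regularizing with the heat flow \cite{GMS,AH}. We isolate the property of $Q_\tau$ which serves the same purpose. Set $\norm{f}_*:=\E(f)^{1/2}+\sqrt{2n+1}\norm{f}$.

\begin{dfn*}
A \emph{$(\tau,N)$-smoothing} of $f\in L_2(\mu)$ is a pair of locally Lipschitz functions $u,G$ such that:
\begin{gather*}
\norm{u-f}\leq3\sqrt\tau N~,\qquad\lip u\leq G~,\qquad\norm{G}\leq e^{n\tau}N~,\\
|u|+G+\sqrt\tau\lip G\leq C_0N\mu(B(\cdot,\sqrt\tau))^{-1/2}~.
\end{gather*}
A pointed space $(X,x)$ is \emph{$r$-smoothable} if every Lipschitz $f$ with compact support in $B(x,r)$ has a $(\tau,\norm{f}_*)$-smoothing for every $0<\tau\leq1/(20n)$.
\end{dfn*}

By Proposition \ref{prop:Q}(b) with $T=1$, we may fix $C_0=C_0(n)$ so that the $(1,r)$-flow assumptions imply $r$-smoothability.

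Given $X_i\to X$ and $r_i\to\infty$, we call a sequence of Lipschitz functions $f_i$ on $X_i$ \emph{admissible} if $\sup_i\norm{f_i}_*<\infty$ and $f_i$ has compact support in $B(x_i,r_i)$ for large $i$. Recovery sequences are admissible, and so are the restrictions of a fixed function in $\Lip_c(Z)$.

\begin{prop}\label{prop:limit}
Let $X_i\to X$, where $X_i$ is $r_i$-smoothable and $r_i\to\infty$.
\begin{enumerate}
\item[(a)] Every admissible sequence has a subsequence converging to some $f\in W^{1,2}(X)$ with $\E(f)^{1/2}\leq\liminf\norm{f_i}_*$.
\item[(b)] $X$ is $\infty$-smoothable.
\item[(c)] If $f_i$ are locally Lipschitz and $f_i\to f\in W^{1,2}_{loc}(X)$, then for all $\eta\in\Lip_c(Z)$:
\[
\int\eta^2|Df|^2d\mu\leq\liminf\int\eta^2|Df_i|^2d\mu_i~.
\]
In particular, $\E(f)\leq\liminf\E_i(f_i)$.
\item[(d)] If the $X_i$ are infinitesimally Hilbertian, so is $X$. In that case $\E_i(\psi_i,u_i)\to\E(\psi,u)$ whenever $\psi_i$ is a recovery sequence for $\psi$, and $u_i\to u\in W^{1,2}(X)$ are locally Lipschitz with bounded energies.
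\end{enumerate}
\end{prop}
\begin{proof}
(a) Pass to a subsequence along which $\norm{f_i}_*$ tends to its limit inferior $N$. For fixed $\tau$, the smoothings $u_i,G_i$ of $f_i$ are uniformly bounded and uniformly Lipschitz on bounded sets. So a subsequence converges locally uniformly to a pair $u^\tau,G^\tau$. The pointwise bounds in the definition pass to the limit. Indeed, the spaces are geodesic, and $\mu(B(z,s))\leq\liminf\mu_i(B(z_i,s))$ whenever $z_i\to z$. Also $\norm{G^\tau}\leq e^{n\tau}N$.

Take a diagonal subsequence for a sequence of values $\tau\to0$. Then $\Vert u^\tau-u^{\tau'}\Vert\leq3(\sqrt\tau+\sqrt{\tau'})N$, so $u^\tau$ converges in $L_2(\mu)$ to some $f$. Since $\norm{u_i-f_i}\leq3\sqrt\tau\norm{f_i}_*$, we have $f_i\to f$. Finally $\E(u^\tau)^{1/2}\leq e^{n\tau}N$, and therefore $\E(f)^{1/2}\leq N$.

(b) The same argument produces a $(\tau,N)$-smoothing of $f$ for every $\tau\leq1/(20n)$. Apply it to a recovery sequence, for which $N\leq\norm{f}_*$.

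(c) We remove the $L_2$ term in (a) by folding the function. Let $\zeta(a)=\mathrm{dist}(a,\eps\mathbb Z)$, so that $|\zeta|\leq\eps$ and $|\zeta'|=1$ off a discrete set. By the chain and Leibniz rules:
\[
\big|\,|D(\eta\,\zeta(f))|-|\eta||Df|\,\big|\leq\eps\lip\eta~,
\]
and the same holds for $f_i$. We may pass to a subsequence realizing the limit inferior, and assume that it is finite. Then $\eta\,\zeta(f_i)$ is admissible and converges to $\eta\,\zeta(f)$. By (a):
\[
\norm{\eta|Df|}\leq\liminf\norm{\eta|Df_i|}+O(\eps)~.
\]
Let $\eps\to0$. The last assertion follows by letting $\eta$ increase to $1$.

(d) Applying (c) to the sum and difference of two recovery sequences gives $\E(f+h)+\E(f-h)\leq2\E(f)+2\E(h)$. Replacing $f,h$ by $f\pm h$ gives the reverse inequality, so $\E$ is quadratic. Applying (c) to $\psi_i+au_i$ and expanding, we obtain:
\[
2a\,\E(\psi,u)\leq\liminf 2a\,\E_i(\psi_i,u_i)+a^2\sup_i\E_i(u_i)~.
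\]
Divide by $|a|$ and let $a\to0$ from either side.
\end{proof}

\section{The Structure Theorem}\label{sec:main}

We can now state our main result.

\begin{thm}\label{thm:main}
Let $(M_i,g_i,x_i)$ be $n$-dimensional and satisfy the $(\kappa_i,r_i)$-flow assumptions, with $\kappa_i\leq1$ and $r_i\to\infty$. Then a subsequence converges in the pointed measured Gromov--Hausdorff sense. Every limit $(X,d,\mu,x)$ is an infinitesimally Hilbertian PI space, and:
\begin{enumerate}
\item If $\kappa_i\to0$, then $X$ is $RCD(0,n)$.
\item Every tangent cone of $X$, at every point, is $RCD(0,n)$.
\item $X$ is rectifiable. That is, up to a $\mu$-null set it is a countable union of Borel sets $A_j$, where $A_j$ is bi-Lipschitz equivalent to a subset of $\Real^{k_j}$, $k_j\leq n$, and $\mu|_{A_j}\ll\mathcal H^{k_j}$.
\item If the diameters of the $M_i$ are bounded, then along the converging subsequence the Laplace eigenvalues satisfy $\lambda_k(M_i)\to\lambda_k(X)$ for every $k$.
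\end{enumerate}
\end{thm}

\begin{rem}
The eigenvalues of $X$ are defined from $\E$ by the min-max formula, so $\lambda_k(X)=\infty$ for $k\geq1$ if $X$ is a point. We do not prove that the dimensions $k_j$ all coincide, as they do under a lower Ricci bound.
\end{rem}

\begin{rem}
Carron--Mondello--Tewodrose \cite{CMT} obtained conclusions of this kind under a Kato bound on the Ricci curvature. They too combine the convergence of energies with an approximate Bakry--Ledoux inequality. We know of no such bound on the Ricci curvature under the flow assumptions.
\end{rem}

We begin with the assertions which follow directly from Section \ref{sec:Q}. By (\ref{eq:doubling}) with $T=1$, we have $\mu_i(B(z,As))\leq Ce^{CA^2}\mu_i(B(z,s))$ for $s\leq1/2$ and $z\in B(x_i,r_i-1)$. Gromov's compactness theorem yields a limit space $X$. It satisfies the doubling inequality in (\ref{eq:PI}), and $\mu(B(x,r))\leq Ce^{Cr^2}$. Spheres in a locally doubling geodesic space are null sets, so the measures of balls converge.

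For $f\in\Lip_c(Z)$ and a ball $B\subset X$ of radius $s\leq1/2$, Theorem \ref{thm:Buser} gives in the limit:
\[
\inf_{a\in\Real}\int_B|f-a|\,d\mu\leq Cs\int_B\lip_a f\,d\mu~.
\]
By (\ref{eq:density}), $X$ is a PI space. By Proposition \ref{prop:limit}, it is infinitesimally Hilbertian and $\infty$-smoothable.

To prove assertion 4, note that $B(x_i,r_i)=M_i$ for large $i$. Take recovery sequences for a basis of a $(k+1)$-dimensional subspace of $W^{1,2}(X)$. Their Gram matrices converge, both for the $L_2$ product and, by Proposition \ref{prop:limit}(d), for the energy. Hence $\limsup\lambda_k(M_i)\leq\lambda_k(X)$. Conversely, consider a subsequence along which $\lambda_k(M_i)$ has a finite limit $\lambda$. By Proposition \ref{prop:limit}(a), the first $k+1$ orthonormal eigenfunctions subconverge to an orthonormal family in $W^{1,2}(X)$. By part (c), $\E(f)\leq\lambda\norm{f}^2$ on its span, so $\lambda_k(X)\leq\lambda$.

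\subsection{Case of $\kappa_i\to0$}

Here we apply Section \ref{sec:Q} to $M_i$ with $T=1/\kappa_i$, and denote the resulting operators by $Q^i_\tau$. Every $\tau>0$ is allowed for large $i$. Moreover $\theta\to0$, $\beta\to1$, and $e(f_i)\to0$ for every admissible sequence, since $\rho\leq(2n+1)\kappa_i$ on $B(x_i,r_i)$.

\begin{lem}\label{lem:heat}
If $f_i\to f$ is admissible, then $Q^i_\tau f_i\to H_{2\tau}f$ locally uniformly for every $\tau>0$.
\end{lem}
\begin{proof}
By Proposition \ref{prop:Q}(b), every subsequence has a further one along which $Q^i_\tau f_i$ converges locally uniformly for all rational $\tau$. For $\psi\in\Lip_c(Z)$, the functions $\tau\mapsto\ip{\psi,Q^i_\tau f_i}$ are uniformly Lipschitz by Proposition \ref{prop:Q}(a). Hence the limit $u_\tau$ exists for all $\tau>0$. As in the proof of Proposition \ref{prop:limit}(a), the functions $u_\tau$ are bounded in $W^{1,2}(X)$.

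Let $\psi\in W^{1,2}(X)$, with recovery sequence $\psi_i$. By Proposition \ref{prop:Q}(a):
\[
\ip{\psi_i,Q^i_\tau f_i-f_i}=-2\int_0^\tau\E_i(\psi_i,Q^i_{\tau'}f_i)\,d\tau'+o(1)~.
\]
The left hand side converges to $\ip{\psi,u_\tau-f}$, because $\norm{\psi_i}\to\norm{\psi}$ makes the tails of $\psi_i$ uniformly small. On the right we use Proposition \ref{prop:limit}(d) and dominated convergence. Thus:
\[
\ip{\psi,u_\tau-f}=-2\int_0^\tau\E(\psi,u_{\tau'})\,d\tau'~.
\]
By uniqueness of weak solutions to the heat equation, $u_\tau=H_{2\tau}f$.
\end{proof}

The next estimate is responsible for the sharp dimension in Theorem \ref{thm:main}. The backward and forward diffusions in $Q_\tau$ each contribute half of its dimensional term.

\begin{prop}\label{prop:dim}
Fix $f,b,\phi\in\Lip_c(Z)$ with $\phi\geq0$. Then as $i\to\infty$, uniformly for $\tau$ in compact subsets of $(0,\infty)$:
\[
\int\phi|\nabla Q^i_\tau f|^2d\mu_i+\frac{4\tau}{n}\Big(\frac{d}{d\tau}\ip{\phi b,Q^i_\tau f}-\int\phi b^2d\mu_i\Big)\leq\int\phi\,Q^i_\tau(|\nabla f|^2)\,d\mu_i+o(1)~.
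\]
\end{prop}
\begin{proof}
We drop the index $i$ and set $\psi=\phi b$. For $\sigma\in[-\tau,0]$ and any function $h$ at time $0$, define:
\begin{align*}
\omega^-_\sigma&=\PP^*_{\sigma,0}df~,&\omega^+_\sigma&=\PP_{-\tau,\sigma}\PP^*df~,\\
h^-_\sigma&=P_{-\tau,\sigma}P^*h~,&h^+_\sigma&=P^*_{\sigma,0}h~.
\end{align*}
All integrals are taken with respect to the normalized volume at the appropriate time. By (\ref{eq:basic}) and (\ref{eq:Bochner}):
\begin{align*}
\frac{d}{d\sigma}\int\phi^+|\omega^+|^2&=-2\int\phi^+|\nabla\omega^+|^2~,\\
\frac{d}{d\sigma}\int\phi^-|\omega^-|^2&=\int\phi^-\big(2|\nabla\omega^-|^2+R|\omega^-|^2\big)~.
\end{align*}
The two differentiated quantities agree at $\sigma=-\tau$. Also $R\geq-\theta$, and $\Vert\omega^+_0-dQ_\tau f\Vert=o(1)$ by Proposition \ref{prop:comm}. Integrating in $\sigma$, we obtain:
\begin{equation}\label{eq:loop}
\int\phi|\nabla Q_\tau f|^2+2\sum_\pm\int_{-\tau}^0\!\int\phi^\pm|\nabla\omega^\pm|^2\,d\sigma\leq\int Q_\tau\phi\,|\nabla f|^2+o(1)~.
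\end{equation}

For every real $a$ we have $(\phi(b-a)^2)^\pm\geq0$, that is, $\phi^\pm a^2\geq2a\psi^\pm-(\phi b^2)^\pm$. Use this at each point with $a=\dv\omega^\pm$, together with $n|\nabla\omega|^2\geq(\dv\omega)^2$:
\begin{equation}\label{eq:trace}
n\int\phi^\pm|\nabla\omega^\pm|^2\geq-2\ip{d\psi^\pm_\sigma,\omega^\pm_\sigma}-\beta\int\phi b^2~.
\end{equation}
Let $J=\ip{\PP^*d\psi,\PP^*df}$. By Proposition \ref{prop:comm}, uniformly in $\sigma$:
\begin{align*}
\ip{d\psi^+_\sigma,\omega^+_\sigma}&=\ip{\PP^*_{\sigma,0}d\psi,\PP_{-\tau,\sigma}\PP^*df}+o(1)=J+o(1)~,\\
\ip{d\psi^-_\sigma,\omega^-_\sigma}&=\ip{dP^*\psi,\PP^*df}=J+o(1)~.
\end{align*}
Similarly, (\ref{eq:v}) and (\ref{eq:derivative}) give $\frac{d}{d\tau}\ip{\psi,Q_\tau f}=-2J+o(1)$. Substituting (\ref{eq:trace}) into (\ref{eq:loop}) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, assertion 1]
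We verify the remaining hypotheses of Theorem \ref{thm:EKS}. By Lemma \ref{lem:heat} and Proposition \ref{prop:Q}(b), for $f\in\Lip_c(Z)$ the function $H_{2\tau}f$ is continuous, and is bounded by $C\norm{f}\mu(B(\cdot,\sqrt\tau))^{-1/2}$. By density, $H_t$ maps $L_2(\mu)$ continuously into $C(X)$, with the topology of locally uniform convergence.

Let $f,h\in\Lip_c(Z)$ with $h\geq\lip_a f$. By Proposition \ref{prop:Q}(c), we have $|\nabla Q^i_\tau f|\leq Q^i_\tau h+o(1)$ locally uniformly. On geodesic spaces, an inequality $\lip u\leq G$ with $G$ continuous is preserved under locally uniform convergence of $u$ and $G$. Hence $\lip H_tf\leq H_th$. Let $h$ decrease to the upper semi-continuous function $\lip_a f$, and then use (\ref{eq:density}). We conclude that:
\[
\lip H_tf\leq H_t|Df|\qquad\forall f\in W^{1,2}(X)~.
\]
In particular, if $|Df|\leq1$ then $H_tf$ is $1$-Lipschitz. Letting $t\to0$ shows that $f$ has a $1$-Lipschitz representative.

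Next, let $f,b,\eta,h\in\Lip_c(Z)$ with $h\geq(\lip_a f)^2$. Apply Proposition \ref{prop:dim} with $\phi=\eta^2$, and bound $|\nabla f|^2$ by $h$ on the right. Divide by $\tau$ and integrate over an interval $[\tau_1,\tau_2]$, which removes the derivative. By Lemma \ref{lem:heat}, Proposition \ref{prop:limit}(c) and Fatou's lemma, the integrated inequality passes to $X$, with $H_{2\tau}$ in place of $Q^i_\tau$. On $X$ all the integrands are continuous in $\tau$. Shrinking the interval to a point and writing $t=2\tau$, we obtain:
\[
\int\eta^2\Big(|DH_tf|^2+\frac{2t}{n}\big(2b\,\Delta H_tf-b^2\big)\Big)d\mu\leq\int\eta^2H_th\,d\mu~.
\]
Let $b\to\Delta H_tf$ in $L_2(\mu)$, and let $h$ decrease to $(\lip_a f)^2$. Then extend to all $f\in W^{1,2}(X)$ by (\ref{eq:density}), using that $H_t$ is continuous from $L_2(\mu)$ to the domain of $\Delta$. Since $\eta$ is arbitrary, (\ref{eq:BLn}) follows.
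\end{proof}

\subsection{Case of bounded $\kappa_i$}

\begin{proof}[Proof of Theorem \ref{thm:main}, assertion 2]
Let $z\in X$, choose $z_i\in M_i$ with $z_i\to z$, and let $s\leq1$. The rescaled space $(X,d/s,\mu/\mu(B(z,s)),z)$ is the limit of the manifolds $(M_i,s^{-2}g_i,z_i)$. These satisfy the $(s^2,r_i')$-flow assumptions with $r_i'\to\infty$. By a diagonal argument, every tangent cone at $z$ is a limit of the kind treated in assertion 1.
\end{proof}

This proof also shows that the rescaled spaces are $\infty$-smoothable, and that the tangent cones are PI spaces. Rectifiability will follow from the next lemma, which says that no new directions appear in a blow-up. It is an analogue of the lower semi-continuity of dimension for $RCD$ spaces \cite{Kitabeppu}.

\begin{lem}\label{lem:rank}
Let $(U,\varphi)$ be a $k$-dimensional chart as in Theorem \ref{thm:Cheeger}, and let $Y$ be a tangent cone at a density point of $U$. Suppose that $F:Y\to\Real^l$ is $1$-Lipschitz and that $\lip(a\cdot F)\equiv1$ for all unit vectors $a$. Then $l\leq k$.
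\end{lem}
\begin{proof}
Let $(X_j,\mu_j)\to(Y,\mu_Y)$ be the rescalings of $X$, realized in a space $Z$. Extend each coordinate $F_p$ to a $1$-Lipschitz function on $Z$, and let $\Gamma_j$ be the Gram matrix $(DF_p\cdot DF_{p'})$ computed on $X_j$. By Theorem \ref{thm:Cheeger}(a) and (b), $\Gamma_j$ has rank at most $k$ almost everywhere on $U$.

Choose $\eta\in\Lip_c(Z)$ with $\int\eta^2d\mu_Y=1$, and set $\nu_j=\eta^2\mu_j$. For a unit vector $a$, we have $|D(a\cdot F)|=1$ on $Y$ by Theorem \ref{thm:Cheeger}(b). So Proposition \ref{prop:limit}(c) gives $\liminf\int a^T\Gamma_ja\,d\nu_j\geq1$. Since the trace of $\Gamma_j$ is at most $l$, this forces $\int\Gamma_j\,d\nu_j\to Id$.

Now let $w$ be a $1$-Lipschitz extension of $(a\cdot F)|_Y$ to $Z$. By the parallelogram identity on $X_j$:
\[
\int|D(a\cdot F-w)|^2d\nu_j\leq2\int a^T\Gamma_ja\,d\nu_j+2\nu_j(Z)-\int|D(a\cdot F+w)|^2d\nu_j~.
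\]
The first two terms on the right tend to $2$. The last integral has limit inferior at least $4$, again by Proposition \ref{prop:limit}(c). So the left hand side tends to $0$. As $|Dw|\leq1$ and $\Gamma_j$ is bounded, it follows that $\int(a^T\Gamma_ja-1)_+\,d\nu_j\to0$. Since also $\int(a^T\Gamma_ja-1)\,d\nu_j\to0$, polarization gives $\int|\Gamma_j-Id|\,d\nu_j\to0$.

Finally, $\nu_j(X_j\setminus U)\to0$ because the base point is a density point of $U$. So for large $j$, the matrix $\Gamma_j$ has rank $l$ on a subset of $U$ of positive measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, assertion 3]
We may assume that $X$ is not a point. Fix a $k$-dimensional chart $(U,\varphi)$. Almost every $z\in U$ is a density point at which $|\cdot|_z$ is a norm and Theorem \ref{thm:Cheeger}(c) holds for all the functions $a\cdot\varphi$, $a\in\mathbb Q^k\setminus\{0\}$. Fix such a point, a tangent cone $Y$ at $z$, and a blow-up $\hat\varphi:Y\to\Real^k$. We claim that $Y=\Real^k$ and that $\hat\varphi$ is a linear isomorphism.

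By assertion 2 and Theorem \ref{thm:split}, $Y=\Real^q\times Y'$, where $q\leq n$ and $Y'$ contains no line. Let $(0,y_0)$ be the base point. Every line through it has the form $s\mapsto(s\xi,y_0)$ with $|\xi|=1$. If $\ell$ is $L$-Lipschitz and equals $Ls$ along such a line, then:
\[
|\ell(p,y)-Ls|\leq L\sqrt{|p-s\xi|^2+d(y,y_0)^2}\qquad\forall s\in\Real~.
\]
Letting $s\to\pm\infty$ gives $\ell(p,y)=L\,p\cdot\xi$. Therefore $\hat\varphi(p,y)=Sp$ for a linear map $S:\Real^q\to\Real^k$ with $|S^Ta|=|a|_z$. In particular $S$ is onto, and $q\geq k$.

Lemma \ref{lem:rank} with $F(p,y)=p$ shows that $q\leq k$. If $Y'$ were not a point, then, since $Y'$ is geodesic, the lemma would also apply to $F(p,y)=(p,d(y,y_0))$, and would give $q+1\leq k$. This proves the claim, and shows that $k\leq n$.

It follows that:
\[
\liminf_{z'\to z}\frac{|\varphi(z')-\varphi(z)|}{d(z',z)}>0~.
\]
Indeed, if the ratio tended to $0$ along $z'_j\to z$, then blowing up at the scales $d(z_j',z)$ would produce a zero of $\hat\varphi$ at distance $1$ from the base point. So $U$ is covered, up to a null set, by the Borel sets:
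\[
\{z\in U\;;\;|\varphi(z')-\varphi(z)|\geq d(z',z)/m\ \ \forall z'\in B(z,1/m)\}~,\qquad m\geq1~.
\]
Divide the $m$-th set into countably many Borel pieces of diameter less than $1/m$. The map $\varphi$ is bi-Lipschitz on each piece, and $\mu\ll\mathcal H^k$ there by Theorem \ref{thm:Cheeger}(d).
\end{proof}

We end with a local form of Theorem \ref{thm:main}. It includes the Cheeger--Colding almost splitting theorem for time slices of a Ricci flow, with no lower bound on the volume.

\begin{cor}
For every $\eps>0$ there is $\delta=\delta(n,\eps)>0$ with the following property. Let $(M,g,x)$ satisfy the $(r^{-2},r)$-flow assumptions, and let $s\leq\delta r$. Then $(M,s^{-2}g,x)$ is $\eps$-close to an $RCD(0,n)$ space in the pointed measured Gromov--Hausdorff sense. If $x$ is the midpoint of a minimizing geodesic of length at least $s/\delta$, this space may be chosen of the form $\Real\times Y$.
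\end{cor}
\begin{proof}
Otherwise, take counterexamples with $\delta_i\to0$. After rescaling, they satisfy the $(\delta_i^2,1/\delta_i)$-flow assumptions, and so they subconverge to an $RCD(0,n)$ space. In the second case this space contains a line, and Theorem \ref{thm:split} applies. In both cases we reach a contradiction.
\end{proof}

\end{document}
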